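\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Flux}{\operatorname{Flux}}

\title[Quadratic area growth and flux]{Minimal surfaces with quadratic area growth and flux of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surfaces, quadratic area growth, flux, catenoid, finite total curvature, removable singularities}

\begin{document}
\begin{abstract}
We show that the plane and the catenoid are the only connected, properly embedded minimal surfaces in \(\R^3\) with quadratic area growth whose flux vectors lie on a line. The genus may be infinite and the density at infinity is arbitrary. An immersed surface in \(\R^n\) with the same two properties has finite total curvature, with a sharp bound in terms of its density. The method also removes isolated singularities near which the flux is discrete modulo a line.
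\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Quadratic area growth does not force a minimal surface to have finite topology, as the singly periodic Scherk surfaces show. Bi~\cite{Bi} recently proved that these surfaces and the catenoid are the only connected, properly embedded minimal surfaces in \(\R^3\) of density two at infinity. His theorem removes the topological hypothesis from Schoen's characterization of the catenoid~\cite{Schoen}. We remove it from the other classical characterization, due to L\'opez, P\'erez and Ros~\cite{LR,PR}, at every finite density.

For a minimal immersion \(X:\Sigma\to\R^n\) of an oriented surface and a cycle \(\gamma\) in \(\Sigma\), the flux
\[
\Flux(\gamma)=\int_\gamma *dX
\]
is the integral of the unit conormal along \(\gamma\). These vectors form a subgroup \(\mathcal F(X)\subset\R^n\). By the \emph{rank} of the flux we mean the dimension of the real span of \(\mathcal F(X)\). We say that \(X\) has \emph{quadratic area growth} if
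\begin{equation}\label{eq:growth}
\Area\{|X|<R\}\le CR^2\qquad\text{for }R\ge1.
\end{equation}

\begin{theorem}\label{thm:classification}
Let \(M\subset\R^3\) be a connected, properly embedded minimal surface without boundary. Suppose that \(M\) has quadratic area growth and flux of rank at most one. Then \(M\) is a plane or a catenoid.
\end{theorem}

This is the case of quadratic area growth of the One-Flux Conjecture of Meeks, P\'erez and Ros (see~\cite{MP}). That conjecture allows three further types of surface: the helicoid, the Riemann examples, and the doubly periodic Scherk surfaces. All three have cubic area growth, so \eqref{eq:growth} cannot be omitted. Theorem~\ref{thm:classification} was known for surfaces of finite total curvature~\cite{LR,PR}. The new step is the following theorem, which does not use embeddedness.

\begin{theorem}\label{thm:finite}
Let \(X:\Sigma\to\R^n\), \(n\ge3\), be a proper minimal immersion of a connected oriented surface with compact, possibly empty, boundary. Suppose that \(X\) has quadratic area growth and flux of rank at most one. Then \(\Sigma\) has finite topology and \(X\) has finite total curvature. If \(\partial\Sigma=\varnothing\) and \(\Theta\) is the density at infinity, then
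\begin{equation}\label{eq:plucker}
\int_\Sigma|K|\,\mathrm dA\le2\pi\Theta(\Theta-1).
\end{equation}
\end{theorem}

Equality holds in \eqref{eq:plucker} for the catenoid. It also holds for every smooth algebraic curve in \(\C^2\) transverse to the line at infinity, so the bound is sharp for each \(\Theta\). The hypothesis on the rank is sharp as well: the singly periodic Scherk surfaces and Karcher's saddle towers~\cite{Karcher} have quadratic area growth, infinite genus, and flux of rank two.

Holomorphic curves have zero flux. For them, the first conclusion of Theorem~\ref{thm:finite} follows from the algebraicity theorem of Bishop and Stoll~\cite{Bishop,Stoll}, and our proof rests on Bishop's work. The Bishop--Stoll theorem also underlies recent results on stable surfaces in \(\R^4\)~\cite{EFM} and on holomorphic curves in cones~\cite{CM}. The surfaces considered here need be neither stable nor holomorphic.

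Theorem~\ref{thm:finite} applies to each end separately. In Corollary~\ref{cor:middle} we use it to show, with no growth hypothesis, that the middle ends of an embedded surface with flux of rank at most one are annuli.

There is also a local version. Gulliver and Lawson~\cite{GL} asked whether a properly embedded minimal surface in a punctured ball of \(\R^3\) extends smoothly across the puncture. They proved this for stable surfaces. Meeks, P\'erez and Ros~\cite{MPR} proved it when the second fundamental form is \(O(|X|^{-1})\). We assume only a condition on the flux.

\begin{theorem}\label{thm:removable}
Let \(X:\Sigma\to B_1\setminus\{0\}\subset\R^n\) be a proper minimal immersion of an oriented surface without boundary. Suppose that the orthogonal projection of \(\mathcal F(X)\) to some hyperplane is a discrete group. Then, near \(0\), the surface is a finite union of punctured branched minimal disks. If \(n=3\) and \(X\) is an embedding, then \(X(\Sigma)\) extends to a smooth embedded minimal surface in \(B_1\).
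\end{theorem}

The hypothesis holds when the flux has rank at most one, and also when \(\mathcal F(X)\) is itself discrete. For flux of rank two we obtain the following restriction at infinity.

\begin{theorem}\label{thm:rank-two}
Let \(X:\Sigma\to\R^3\) be a proper minimal immersion of a connected oriented surface without boundary, with quadratic area growth. Suppose that \(\mathcal F(X)\subset e_3^\perp\). Then every tangent cone at infinity is a sum of planes and of half-planes bounded by \(\R e_3\), and the density at infinity is an integer.
\end{theorem}

These results are partial answers to the main questions left open by~\cite{Bi}. We do not classify the surfaces of density three, and we settle neither the One-Flux Conjecture nor the Gulliver--Lawson problem in general. Our theorems do not imply Bi's theorem, whose proof is much deeper, and we do not use it.

We now describe the proofs. Suppose that \(\mathcal F(X)\subset\R e_n\). The first \(n-1\) coordinates of \(X\) are then the real parts of a holomorphic map \(w:\Sigma\to\C^{n-1}\), and
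\[
|dX|^2\le|dw|^2\le2|dX|^2.
\]
For \(n=3\), these are the holomorphic functions that define the L\'opez--Ros deformation. The difficulty is that \(w\) might not be proper. Its real part does not see \(x_n\), and intrinsic distances on \(\Sigma\) are not controlled by extrinsic ones. For the helicoid, \(w\) is indeed not proper.

We therefore work with the graph \(Y=(X,w)\). It is again a proper minimal immersion with quadratic area growth, so
\[
\int_{\{|Y|>1\}}\frac{|Y^\perp|^2}{|Y|^4}\,\mathrm dA<\infty.
\]
Thus the position vector is almost tangent on average. The projection onto the factor \(\C^{n-1}\) shortens tangent vectors by at most a fixed factor. In Section~\ref{sec:projections} we combine these two facts to obtain the pointwise bound \(|w|\ge|Y|/3\) outside a compact set. Hence \(w\) is a proper holomorphic curve with quadratic area growth. In Sections~\ref{sec:holomorphic} and~\ref{sec:finite} we extend this curve across the hyperplane at infinity. The genus bound for projective curves then gives \eqref{eq:plucker}.

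Near an isolated singularity of \(X\), the imaginary part of \(w\) need not converge. In Section~\ref{sec:singularities} we show that \(Y\) has only finitely many limit points over the singularity, and we argue as before at each of them. In Section~\ref{sec:rank-two} we adjoin only the conjugate of \(x_3\). At most two tangent planes of the resulting cone pass through any ray other than the axis, which forces its faces to continue straight. Theorem~\ref{thm:classification} is proved in Section~\ref{sec:catenoid}.

\subsection*{AI disclosure}
The arguments and the text of this paper were produced by a large language model.

\section{Area bounds and linear projections}\label{sec:projections}

Let \(Y:\Sigma\to\R^N\) be a minimal immersion, and write \(Y=Y^T+Y^\perp\) for the tangential and normal parts of the position vector. Areas are counted with multiplicity. In this section we assume one of the following.
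\begin{enumerate}
\item[(A)] \(\partial\Sigma\) is compact, \(Y\) is proper, and \(Y\) has quadratic area growth.
\item[(B)] \(\partial\Sigma=\varnothing\), and \(Y\) is a proper map into \(B_\rho\setminus\{0\}\).
\end{enumerate}
Put \(\Sigma_*=\{|Y|>1\}\) in case (A) and \(\Sigma_*=\{|Y|<\rho/2\}\) in case (B). The first lemma is a standard form of the monotonicity formula~\cite{Simon}.

\begin{lemma}\label{lem:monotonicity}
In case \textup{(B)}, the ratio \(r^{-2}\Area\{|Y|<r\}\) is finite and nondecreasing for \(0<r<\rho\). In both cases,
\begin{equation}\label{eq:normal-integral}
\int_{\Sigma_*}\frac{|Y^\perp|^2}{|Y|^4}\,\mathrm dA<\infty.
\end{equation}
\end{lemma}
\begin{proof}
In case (B), put \(a(r)=\Area\{|Y|<r\}\). Let \(s<r\) be regular values of \(|Y|\). Since \(\operatorname{div}_\Sigma Y=2\),
\[
2\Area\{s<|Y|<r\}=\int_{\{|Y|=r\}}|Y^T|-\int_{\{|Y|=s\}}|Y^T|
\le r\operatorname{Length}\{|Y|=r\}.
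\]
Letting \(s\downarrow0\) shows that \(a(r)\) is finite. By the coarea formula, \(2a(r)\le ra'(r)\) for almost every \(r\). Hence \(a(r)/r^2\) is nondecreasing.

In either case, let \(\chi\ge0\) be a smooth function such that \(\chi(|Y|)\) has compact support in the interior of \(\Sigma\setminus\{Y=0\}\). The first variation formula for \(\chi(|Y|)Y/|Y|^2\) gives
\[
2\int\chi(|Y|)\frac{|Y^\perp|^2}{|Y|^4}\,\mathrm dA
=-\int\chi'(|Y|)\frac{|Y^T|^2}{|Y|^3}\,\mathrm dA
\le\int\frac{|\chi'(|Y|)|}{|Y|}\,\mathrm dA.
\]
Take \(\chi\) to be one between a fixed shell and a variable shell \(\{r<|Y|<2r\}\), with \(|\chi'|\le2/r\) on the latter. The variable shell contributes at most \(2r^{-2}\Area\{|Y|<2r\}\), which is bounded. Letting \(r\to\infty\) in case (A) and \(r\to0\) in case (B) proves \eqref{eq:normal-integral}.
\end{proof}

\begin{proposition}\label{prop:projection}
Let \(L\) be an orthogonal projection of \(\R^N\) such that
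\begin{equation}\label{eq:tangent-bound}
|Lv|^2\ge\tfrac12|v|^2
\end{equation}
for every vector \(v\) tangent to \(Y\). Then
\[
|LY|\ge\tfrac13|Y|
\]
at all points where \(|Y|\) is sufficiently large in case \textup{(A)}, and at all points where \(|Y|\) is sufficiently small in case \textup{(B)}.
\end{proposition}
\begin{proof}
Suppose that \(|LY(p)|<r/3\), where \(r=|Y(p)|\). Let \(\Sigma_p\) be the preimage of the ball \(B_{r/10}(Y(p))\). On \(\Sigma_p\),
\[
\frac{9r}{10}\le|Y|\le\frac{11r}{10},\qquad
|LY|\le\frac{13r}{30}\le\frac12|Y|.
\]
On the other hand, \eqref{eq:tangent-bound} applies to \(Y^T\) and gives
\[
|LY|\ge\frac7{10}|Y^T|-|Y^\perp|\ge\frac7{10}|Y|-\frac{17}{10}|Y^\perp|.
\]
Hence \(|Y^\perp|\ge|Y|/9\) on \(\Sigma_p\).

For large \(r\) in case (A), and for small \(r\) in case (B), \(\Sigma_p\) has no boundary and is properly immersed in \(B_{r/10}(Y(p))\). By monotonicity its area is at least \(\pi r^2/100\). Therefore
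\[
\int_{\Sigma_p}\frac{|Y^\perp|^2}{|Y|^4}\,\mathrm dA\ge\frac{\pi}{81\cdot121}.
\]
By \eqref{eq:normal-integral}, the integral over \(\{9r/10\le|Y|\le11r/10\}\) tends to zero as \(r\to\infty\) in case (A) and as \(r\to0\) in case (B). So no such point \(p\) exists for these values of \(r\).
\end{proof}

\section{Holomorphic coordinates}\label{sec:holomorphic}

Let \(X=(x_1,\dots,x_n):\Sigma\to\R^n\) be a minimal immersion of an oriented surface, and give \(\Sigma\) the induced complex structure. The forms
\[
\phi_j=dx_j+i*dx_j
\]
are holomorphic and satisfy
\begin{equation}\label{eq:null}
\sum_{j=1}^n\phi_j^2=0,\qquad \sum_{j=1}^n|\phi_j(v)|^2=2|dX(v)|^2
\end{equation}
for every tangent vector \(v\). The period of \((\phi_1,\dots,\phi_n)\) along a cycle \(\gamma\) is \(i\Flux(\gamma)\).

Suppose that the projection \(\Lambda\) of \(\mathcal F(X)\) to \(\R^{n-1}=\{x_n=0\}\) is discrete. Then \(Z=\C^{n-1}/i\Lambda\) is a complete flat K\"ahler manifold with positive injectivity radius. Choosing a constant of integration on each component of \(\Sigma\), we define
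\begin{equation}\label{eq:lift}
w=\int(\phi_1,\dots,\phi_{n-1}):\Sigma\to Z,\qquad Y=(X,w):\Sigma\to\R^n\times Z.
\end{equation}
If \(\mathcal F(X)\subset\R e_n\), then \(\Lambda=0\) and \(Z=\C^{n-1}\).

\begin{lemma}\label{lem:lift}
The map \(w\) is a holomorphic immersion and \(Y\) is a conformal minimal immersion. For every tangent vector \(v\),
\begin{equation}\label{eq:metric-comparison}
|dw(v)|^2\le2|dX(v)|^2,\qquad |dY(v)|^2\le3|dX(v)|^2,\qquad |dw(v)|^2\ge\tfrac12|dY(v)|^2.
\end{equation}
\end{lemma}
\begin{proof}
By the first identity in \eqref{eq:null}, \(|\phi_n(v)|^2\le|dw(v)|^2\). By the second, \(|dw(v)|^2+|\phi_n(v)|^2=2|dX(v)|^2\). Thus
\[
|dX(v)|^2\le|dw(v)|^2\le2|dX(v)|^2,
\]
and \eqref{eq:metric-comparison} follows. Both \(X\) and \(w\) are conformal and harmonic, so the same is true of \(Y\).
\end{proof}

We use two theorems on analytic sets; see~\cite{Chirka}. By Remmert's theorem, the image of a proper holomorphic map is an analytic set. Bishop's extension theorem~\cite{Bishop} states the following. Let \(U\) be a Hermitian manifold, let \(E\) be a proper analytic subset of \(U\), and let \(A\) be a closed analytic subset of \(U\setminus E\) of pure dimension one and finite area. Then the closure of \(A\) in \(U\) is analytic of pure dimension one.

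\begin{lemma}\label{lem:punctures}
Let \(E\) be a compact proper analytic subset of a Hermitian manifold \(U\). Let \(w:\Sigma'\to U\setminus E\) be a proper holomorphic immersion of a Riemann surface without boundary, with finite area. Then \(\Sigma'\) contains finitely many disjoint punctured disks \(D_1^*,\dots,D_k^*\) with the following properties.
\begin{enumerate}
\item The map \(w\) extends holomorphically across each puncture, with value in \(E\).
\item The image of \(\Sigma'\setminus\bigcup_iD_i^*\) is disjoint from a neighborhood of \(E\).
\end{enumerate}
\end{lemma}
\begin{proof}
Put \(A=w(\Sigma')\). By the two theorems above, \(\overline A\) is an analytic curve in \(U\). None of its irreducible components lies in \(E\), since \(A\) is dense in \(\overline A\). Hence \(\overline A\cap E\) is discrete, and it is finite because \(E\) is compact.

Near each point of \(\overline A\cap E\), the curve \(\overline A\) has finitely many branches, each parametrized injectively by a disk. If these disks are small, their images are smooth and pairwise disjoint away from the centers. The rest of \(A\) avoids a neighborhood of \(E\).

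Over each punctured branch, \(w\) is a proper local biholomorphism, hence a finite unbranched covering. A connected finite covering of a punctured disk is equivalent to \(\zeta\mapsto\zeta^m\) on a punctured disk. We take the \(D_i^*\) to be the components of these coverings.
\end{proof}

\section{Finite total curvature}\label{sec:finite}

Throughout this section, \(X\) satisfies the hypotheses of Theorem~\ref{thm:finite}. Rotate so that \(\mathcal F(X)\subset\R e_n\), and define \(w\) and \(Y\) by \eqref{eq:lift}.

\subsection{Extension across the ends}

\begin{proposition}\label{prop:proper}
The map \(w:\Sigma\to\C^{n-1}\) is proper and has quadratic area growth. Its area in the Fubini--Study metric is finite.
\end{proposition}
\begin{proof}
Since \(|Y|\ge|X|\), the map \(Y\) is proper. By \eqref{eq:growth} and \eqref{eq:metric-comparison}, it has quadratic area growth. The last inequality in \eqref{eq:metric-comparison} is \eqref{eq:tangent-bound} for the projection onto \(\C^{n-1}\). Proposition~\ref{prop:projection} therefore gives a compact set \(\Sigma_0\subset\Sigma\) outside which
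\[
|w|\ge\tfrac13|Y|\ge\tfrac13|X|.
\]
Thus \(w\) is proper, and \(\{|w|<R\}\subset\Sigma_0\cup\{|X|<3R\}\). By \eqref{eq:growth} and \eqref{eq:metric-comparison} again, \(w\) has quadratic area growth.

Let \(\mathrm dA_w\) be the Euclidean area element of \(w\), and let \(w^\perp\) be the part of \(w\) normal to the curve. The Fubini--Study form \(\frac i2\partial\bar\partial\log(1+|w|^2)\) restricts to
\[
\frac{1+|w^\perp|^2}{(1+|w|^2)^2}\,\mathrm dA_w.
\]
On \(\{|w|>1\}\), the function \(|w|^{-4}\) is integrable by quadratic area growth. The function \(|w^\perp|^2|w|^{-4}\) is integrable there by Lemma~\ref{lem:monotonicity}, applied to the minimal immersion \(w\). Finally, \(\{|w|\le1\}\) is compact.
\end{proof}

\begin{proposition}\label{prop:meromorphic}
There are a compact Riemann surface \(\overline\Sigma\), possibly with boundary, and interior points \(p_1,\dots,p_k\) such that \(\Sigma\) is biholomorphic to \(\overline\Sigma\setminus\{p_1,\dots,p_k\}\). The map \(w\) and the forms \(\phi_1,\dots,\phi_n\) are meromorphic on \(\overline\Sigma\).
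\end{proposition}
\begin{proof}
Choose \(R_0>0\) with \(|w|<R_0\) on \(\partial\Sigma\). Let \(U=\mathbb{CP}^{n-1}\setminus\overline B_{R_0}\), let \(E\) be the hyperplane at infinity, and put \(\Sigma'=\{|w|>R_0\}\). By Proposition~\ref{prop:proper}, Lemma~\ref{lem:punctures} applies.

Outside the resulting punctured disks \(w\) is bounded, so their complement in \(\Sigma\) is compact. Adding the punctures gives \(\overline\Sigma\), and \(w\) extends to a holomorphic map \(\overline\Sigma\to\mathbb{CP}^{n-1}\). Hence \(\phi_j=dw_j\) is meromorphic for \(j<n\). By \eqref{eq:null}, \(\phi_n^2\) is meromorphic, so \(\phi_n\) has no essential singularity.
\end{proof}

\subsection{The curvature bound}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Proposition~\ref{prop:meromorphic}, \(\Sigma\) has finite topology and the Gauss map \([\phi_1:\dots:\phi_n]\) extends holomorphically to \(\overline\Sigma\). The total curvature is a fixed multiple of the area of this map, so it is finite.

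Now suppose that \(\partial\Sigma=\varnothing\). Let \(m_i\ge1\) be the largest order of a pole of a component of \(w\) at \(p_i\). Since \(|\phi_n|\le|dw|\), the largest order of a pole of \(\phi_1,\dots,\phi_n\) at \(p_i\) is \(m_i+1\). Thus the end \(p_i\) has multiplicity \(m_i\). The formulas of Chern--Osserman and Jorge--Meeks~\cite{CO,JM} read
\begin{equation}\label{eq:gauss-bonnet}
\Theta=\sum_{i=1}^km_i,\qquad \int_\Sigma|K|\,\mathrm dA=2\pi\bigl(\Theta-\chi(\Sigma)\bigr).
\end{equation}

The image \(w(\overline\Sigma)\) is an irreducible projective curve. Let \(\delta\) be its degree and \(S\) its normalization. Then \(w\) factors through a holomorphic map \(\overline\Sigma\to S\) of some degree \(d\ge1\). Pulling back the hyperplane at infinity gives
\[
d\delta=\sum_im_i=\Theta.
\]
Let \(S_0\subset S\) be the complement of the points at infinity. There are at most \(\delta\) such points, and \(S\) has genus at most \((\delta-1)(\delta-2)/2\). Therefore
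\[
-\chi(S_0)\le(\delta-1)(\delta-2)-2+\delta=\delta(\delta-2).
\]
Since \(w\) is an immersion on \(\Sigma\), the map \(\Sigma\to S_0\) is an unbranched covering of degree \(d\). Hence \(-\chi(\Sigma)\le\Theta(\delta-2)\), and \eqref{eq:gauss-bonnet} gives
\[
\int_\Sigma|K|\,\mathrm dA\le2\pi\Theta(\delta-1)\le2\pi\Theta(\Theta-1).\qedhere
\]
\end{proof}

\section{Isolated singularities}\label{sec:singularities}

Let \(X\) satisfy the hypotheses of Theorem~\ref{thm:removable}. Rotate so that the given hyperplane is \(\{x_n=0\}\), and define \(Z\), \(w\) and \(Y\) as in Section~\ref{sec:holomorphic}. Let \(\mu\) be the area measure of \(Y\) on \(B_1\times Z\), and write \(x\) for the coordinate in \(B_1\). By Lemma~\ref{lem:monotonicity} applied to \(X\), and by \eqref{eq:metric-comparison},
\begin{equation}\label{eq:tube-area}
\mu(B_r\times Z)\le C_0r^2\qquad\text{for }0<r\le3/4.
\end{equation}
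Put
\[
\mathcal S=\overline{Y(\Sigma)}\cap(\{0\}\times Z).
\]

\begin{lemma}\label{lem:limit-points}
The set \(\mathcal S\) is finite. If \(q_j\in\Sigma\) and \(X(q_j)\to0\), then a subsequence of \(Y(q_j)\) converges to a point of \(\mathcal S\).
\end{lemma}
\begin{proof}
We first check that the varifold of \(Y\) is stationary in \(B_1\times Z\). Let \(\xi\) be a smooth vector field with compact support in \(B_1\times Z\). Choose a smooth function \(\chi\) with \(\chi=0\) on \([0,1]\) and \(\chi=1\) on \([2,\infty)\). Since \(X\) is proper, \(\chi(|x|/s)\xi\) restricts to a compactly supported field along \(\Sigma\), and its first variation vanishes. By \eqref{eq:tube-area}, the term containing \(\chi'\) is \(O(s^{-1}\mu(B_{2s}\times Z))=O(s)\). Letting \(s\downarrow0\) proves stationarity.

Fix \(0<\rho_0<1/4\) smaller than the injectivity radius of \(Z\). By the monotonicity formula,
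\begin{equation}\label{eq:lower-density}
\mu(B_\rho(P))\ge\pi\rho^2
\end{equation}
for \(0<\rho\le\rho_0\) and every \(P\in\overline{Y(\Sigma)}\) with \(|x(P)|\le1/2\).

Suppose that \(P_1,\dots,P_k\) are distinct points of \(\mathcal S\). For small \(\rho\), the balls \(B_\rho(P_i)\) are disjoint and lie in \(B_\rho\times Z\). Equations~\eqref{eq:tube-area} and \eqref{eq:lower-density} give \(k\pi\le C_0\). Thus \(\mathcal S\) is finite.

If \(Y(\{|X|\le1/2\})\) were unbounded, it would contain the centers of infinitely many disjoint balls of radius \(\rho_0\). These balls lie in \(B_{3/4}\times Z\), contrary to \eqref{eq:tube-area} and \eqref{eq:lower-density}. The set is therefore bounded, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removable}]
Fix \(P\in\mathcal S\). Choose \(\rho<\rho_0\) so that \(B_\rho(P)\) contains no other point of \(\mathcal S\). Identify this ball with a Euclidean ball in \(\R^n\times\C^{n-1}\) centered at \(P=0\).

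The restriction of \(Y\) to \(Y^{-1}(B_\rho)\) is a proper map into \(B_\rho\setminus\{0\}\). Indeed, on the preimage of a compact subset of \(B_\rho\setminus\{0\}\), the function \(|X|\) is bounded away from zero by Lemma~\ref{lem:limit-points}, and \(X\) is proper. By Lemma~\ref{lem:lift} and case (B) of Proposition~\ref{prop:projection}, there is \(0<\rho_1<\rho\) such that
\begin{equation}\label{eq:local-proper}
\tfrac13|Y|\le|w|\le|Y|\qquad\text{on }\{|Y|\le\rho_1\}.
\end{equation}

Put
\[
\Sigma'=\{|Y|<\rho_1,\ |w|<\rho_1/3\},\qquad U=\{|w|<\rho_1/3\}\subset\C^{n-1}.
\]
For \(0<a<b<\rho_1/3\), equation~\eqref{eq:local-proper} gives
\[
\Sigma'\cap\{a\le|w|\le b\}=\{a\le|Y|\le3b\}\cap\{a\le|w|\le b\},
\]
and this set is compact. Thus \(w:\Sigma'\to U\setminus\{0\}\) is proper. Its area is finite by \eqref{eq:tube-area}.

Apply Lemma~\ref{lem:punctures} with \(E=\{0\}\). We obtain finitely many punctured disks containing all points at which \(|Y|\) is sufficiently small. By \eqref{eq:local-proper}, \(X\) tends to zero at each puncture. It therefore extends harmonically and conformally, as a branched minimal disk. By Lemma~\ref{lem:limit-points}, the disks obtained from the finitely many points of \(\mathcal S\) contain \(\{|X|<r\}\) for small \(r\). This proves the first assertion.

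Suppose that \(n=3\) and that \(X\) is an embedding. After a rotation and a \(C^1\) change of parameter, each disk has the local form \(\eta\mapsto(\eta^m,u(\eta))\in\C\times\R\). If \(m\ge2\), the continuous function
\[
u(\eta)-u(e^{2\pi i/m}\eta)
\]
has sum zero on each orbit of the rotation by \(2\pi/m\). It then vanishes somewhere on every small circle, contrary to injectivity. Hence \(m=1\), and each disk is smooth and embedded near \(0\).

Two such disks through \(0\) would meet at other points near \(0\). This is clear if they are transverse at \(0\), and follows from the maximum principle if they are tangent. So there is at most one disk.
\end{proof}

\section{Tangent cones for flux of rank two}\label{sec:rank-two}

Let \(X\) satisfy the hypotheses of Theorem~\ref{thm:rank-two}. Then \(\phi_3\) is exact. Choose a holomorphic function \(h\) with \(dh=\phi_3\) and \(\operatorname{Re}h=x_3\), and now put
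\[
Y=(X,h):\Sigma\to\R^3\times\C.
\]
Write \(\Pi\) for the projection onto \(\R^3\). The map \(Y\) is conformal and harmonic, and
\begin{equation}\label{eq:rank-two-metric}
|dX|^2\le|dY|^2\le2|dX|^2.
\end{equation}
It is therefore a proper minimal immersion with quadratic area growth. Each of its tangent planes belongs to the compact family
\begin{equation}\label{eq:planes}
P_N=\bigl\{\bigl(v,\ v_3+i\det(N,v,e_3)\bigr):v\in N^\perp\bigr\},\qquad N\in S^2.
\end{equation}
Let \(\ell\subset\R^3\times\C\) be the line spanned by \((e_3,1)\).

\begin{lemma}\label{lem:two-planes}
A point outside \(\ell\) lies in at most two of the planes \(P_N\).
\end{lemma}
\begin{proof}
Suppose that \((v,v_3+is)\in P_N\). If \(v\) is a multiple of \(e_3\), then \(s=0\) and the point lies on \(\ell\). Otherwise \(v\) and \(v\times e_3\) are linearly independent. The equations
\[
N\cdot v=0,\qquad N\cdot(v\times e_3)=s
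\]
then define an affine line in \(\R^3\), which meets \(S^2\) in at most two points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank-two}]
Let \(C\) be the varifold limit of \(R_j^{-1}X\), where \(R_j\to\infty\). Pass to a subsequence along which \(R_j^{-1}Y\) converges to a stationary integral cone \(\widehat C\). Its tangent planes belong to the family \eqref{eq:planes}, since that family is closed.

By \eqref{eq:rank-two-metric} and Proposition~\ref{prop:projection}, \(|X|\ge|Y|/3\) outside a compact set. Thus \(\Pi\) is uniformly proper on the images of \(R_j^{-1}Y\), and no mass over a bounded region of \(\R^3\) escapes to infinity. It follows that \(\Pi_\#\widehat C=C\).

The link of \(\widehat C\) is a stationary integral \(1\)-varifold in \(S^4\). By Allard and Almgren~\cite{AA}, it is a finite sum of geodesic arcs with integer multiplicities. At each vertex, the outgoing unit tangents, weighted by multiplicity, sum to zero.

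Consider a vertex outside \(\ell\). By Lemma~\ref{lem:two-planes}, the arcs at this vertex lie on at most two great circles. The tangent lines of two distinct great circles at a common point are linearly independent. The balancing condition therefore holds on each circle separately. Consequently, the multiplicity along each great circle is locally constant away from \(\ell\).

Thus \(\widehat C\) is a sum of planes \(P_N\) and of halves of such planes bounded by \(\ell\). The projection \(\Pi\) maps \(P_N\) isomorphically onto \(N^\perp\), and it maps \(\ell\) onto \(\R e_3\). Hence \(C\) has the stated form.

Finally, a varifold limit of minimal surfaces without boundary has no boundary modulo two~\cite{White}. So the number of half-planes in \(C\), counted with multiplicity, is even. Each contributes \(1/2\) to the density, which is therefore an integer.
\end{proof}

\section{Catenoid rigidity}\label{sec:catenoid}

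A properly embedded surface without boundary in \(\R^3\) is orientable, so the preceding results apply to it. If it is connected, minimal and has more than one end, then its ends are ordered by height. Those which are neither highest nor lowest are called \emph{middle ends}.

\begin{corollary}\label{cor:middle}
Let \(M\subset\R^3\) be a connected, properly embedded minimal surface without boundary, with flux of rank at most one. Then every middle end of \(M\) is an annulus asymptotic to a plane or to an end of a catenoid.
\end{corollary}
\begin{proof}
By Collin, Kusner, Meeks and Rosenberg~\cite{CKMR}, every middle end has a representative with compact boundary and quadratic area growth. By Theorem~\ref{thm:finite}, this representative has finite topology and finite total curvature. An embedded end of finite total curvature is planar or catenoidal~\cite{Schoen}.
\end{proof}

We recall the theorem of L\'opez--Ros and P\'erez--Ros~\cite{LR,PR}. Suppose that a connected, properly embedded minimal surface in \(\R^3\) has finite total curvature and horizontal ends, and that all its flux vectors are vertical. Then it is a plane or a catenoid.

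\begin{proof}[Proof of Theorem~\ref{thm:classification}]
By Theorem~\ref{thm:finite}, \(M\) has finite total curvature. Its ends are therefore planar or catenoidal, and they are parallel because \(M\) is embedded. Rotate so that they are horizontal.

If every end is planar, then \(x_3\) is a bounded harmonic function on a compact Riemann surface with finitely many punctures. It is then constant, and \(M\) is a plane.

Otherwise \(M\) has a catenoidal end. The flux of a loop around this end is a nonzero vertical vector. Since the flux has rank at most one, every flux vector is vertical. By the theorem just recalled, \(M\) is a catenoid.
\end{proof}

\end{document}
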